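# Exponential ergodicity for randomly driven Ising ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber dynamics of a finite-range Ising ferromagnet in a magnetic field which is uniform in space and random in time. Mean-field theory and simulations have suggested that this system has a phase with broken symmetry. We prove that it has none: in every dimension, at every positive temperature and for arbitrarily weak driving, the initial state is forgotten exponentially fast. The proof shows that a uniform increase of the field reverses the stochastic order of the two extremal solutions within a time independent of the volume.

## 1 Introduction

We consider spins $\sigma_x\in\{-1,1\}$, $x\in\mathbb Z^d$, which flip at rate
$$
w\Big(\beta\sigma_x\Big(\sum_{y\sim x}\sigma_y+h\,\xi_{\lfloor t/\tau\rfloor}\Big)\Big),\qquad w(u)=\frac1{1+e^{2u}}. \tag{1.1}
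$$
Here $\beta,h,\tau>0$, and the $\xi_n$ are independent symmetric signs. All spins thus feel the same field, which is redrawn every $\tau$ units of time. Our main result is that (1.1) is exponentially ergodic for all $d,\beta,h,\tau$. The same holds for general finite-range ferromagnets, for other flip rates, and for any non-degenerate i.i.d., finite-state Markov or Ornstein–Uhlenbeck driving.

The model (1.1) is the randomly driven Ising ferromagnet of Hausmann and Ruján [15, 16]. A variant with uniformly distributed fields is due to Acharyya [1]. The basic question is whether ferromagnetic order survives the driving. Order is measured by the long-time average $Q$ of the magnetisation. Mean-field theory predicts a transition to a phase with $Q\ne0$, and simulations on the square lattice were reported to support this picture [1, 16]; see also the review [8]. To our knowledge, the question has not been decided rigorously in any dimension $d\ge2$. We show that $Q=0$ for all parameters, and that all moments of the stationary magnetisation are smooth in the parameters.

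The mechanism is that the field occasionally keeps its sign for a long time, during which the favoured phase nucleates and spreads. This observation alone does not give ergodicity. After a finite time, a positive density of sites still remembers the initial state, and this memory could be amplified during the much longer wait for the next such occasion.

For order-preserving systems, amplification can be excluded by showing that two solutions exchange their order with positive probability, see e.g. [7]. On an infinite lattice, however, independently evolving configurations are almost surely not ordered. We therefore work with the conditional laws given the field. For any $a<b$, we prove that the dynamics with field $b$ started from all minus stochastically dominates, at some finite time, the dynamics with field $a$ started from all plus. This domination is exact and holds on the whole lattice, so no error is left to be amplified. Its proof assumes no mixing property of the Gibbs measures.

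### 1.1 Literature

For a constant field, exponential ergodicity of the nearest-neighbour model holds above the critical temperature [21] and in every non-zero field [9]. Crawford and De Roeck [9] also show that this property is stable under small perturbations of the rates. These results do not reach (1.1) at low temperature, where the field keeps crossing the coexistence line.

Fields which are random in space and constant in time destroy the phase transition for $d=2$ [4], even with exponential decay of correlations [2, 11]. Weak fields of this kind do not destroy it for $d\ge3$ [6]. Our result is a counterpart for temporal randomness, with no restriction on the dimension. Further non-rigorous studies of temporal randomness include [5, 23]. For mean-field diffusions, conditions under which a common noise restores uniqueness are given in [10].

Ergodicity through an exchange of order goes back to Dubins and Freedman [12]. General versions are due to Kamihigashi and Stachurski [18] and to Butkovsky and Scheutzow [7], and the last step of our proof is an argument of this type. Letting the noise imitate a forcing of fixed sign, and using comparison to make its effect uniform in the initial state, is a technique from stochastic PDEs [7, 22].

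We also use duplicated spin variables [19] and the Edwards–Sokal coupling [13], whose combination is a form of cluster swapping [25], as well as the censoring inequality of Peres and Winkler [24].

### 1.2 Structure of the paper

Section 2 defines the model and states Theorem 2.1 with two corollaries. Section 3 contains the proofs, moving from Gibbs measures to constant fields and then to random fields. Two standard tools are proved in the appendices.

### 1.3 Notation

We write $\operatorname{dist}$ for the $\ell^\infty$ distance, with $\operatorname{dist}(x,\emptyset)=\infty$. Configurations are ordered pointwise, and $+$ and $-$ denote the constant ones. For probability measures, $\mu\preceq\nu$ means that $\mu(f)\le\nu(f)$ for all increasing local functions $f$. By Strassen's theorem, this is equivalent to the existence of an ordered coupling. For this fact and the FKG inequality we refer to [20, Chapter II]. Positive constants $C,c$ need not be the same at different occurrences.

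## 2 Setting and main result

Let $V$ be a subset of $\mathbb Z^d$ or of a torus $(\mathbb Z/N\mathbb Z)^d$. Fix $r\in\mathbb N$ and $K>0$. We are given couplings $J_{xy}=J_{yx}\ge0$, with $J_{xx}=0$, and static fields $g_x\in\mathbb R$ such that
$$
J_{xy}=0\ \text{ if }\operatorname{dist}(x,y)>r,\qquad |g_x|+\sum_{y\in V}J_{xy}\le K. \tag{2.1}
$$
The inverse temperature is absorbed into the couplings and fields. Boundary conditions can be absorbed into $g$.

Let $w:\mathbb R\to(0,1]$ be non-increasing with $w(u)=e^{-2u}w(-u)$. This includes the heat-bath rate in (1.1) and the Metropolis rate $1\wedge e^{-2u}$. At time $t$, the spin at $x$ flips at rate $w(\sigma_x\lambda_x(\sigma,t))$, where
$$
\lambda_x(\sigma,t)=\sum_{y\in V}J_{xy}\sigma_y+g_x+H_t .
$$
The driving field $(H_t)_{t\in\mathbb R}$ is of one of the following types.

- **(D1)** $H_t=\xi_{\lfloor t/\tau\rfloor}$, where $\tau>0$ and the $\xi_n$ are i.i.d. real random variables which are not almost surely constant.
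- **(D2)** $H_t=\varphi(Z_t)$, where $Z$ is a stationary irreducible continuous-time Markov chain on a finite set and $\varphi$ is not constant.
- **(D3)** $H$ is a stationary Ornstein–Uhlenbeck process with arbitrary mean and positive variance.

All solutions are constructed on one probability space. Independently of $H$ and of each other, the sites carry Poisson processes of rate $2$ on $\mathbb R$, whose points we call *rings*. Each ring has an independent uniform sign $\iota\in\{-1,1\}$ and an independent uniform mark $U\in(0,1)$. At a ring $(x,t)$, the spin at $x$ is set to $\iota$ if $U\le w(-\iota\lambda_x(\sigma,t))$, and is left unchanged otherwise.

Let $X^\eta_{s,t}$ be the configuration obtained from $\eta$ by using the rings in $(s,t]$. It is well defined by Appendix A. Since $J\ge0$ and $w$ is non-increasing,
$$
X^\eta_{s,t}\ \text{ is non-decreasing in }\eta\text{ and in the path }H. \tag{2.2}
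$$
We write $P^H_{s,t}(\eta,\cdot)$ for the law of $X^\eta_{s,t}$ given $H$, and $P^a_t$ for the semigroup with constant field $H\equiv a$.

**Theorem 2.1.** *Assume (2.1) and one of (D1)–(D3). There are $C,c>0$, depending only on $d,r,K,w$ and the law of $H$, such that for all $x\in V$ and $s\le t$*
$$
\mathbb P\big(X^\eta_{s,t}(x)\ne X^\zeta_{s,t}(x)\text{ for some }\eta,\zeta\big)\le Ce^{-c(t-s)}. \tag{2.3}
$$
*Moreover, the following hold.*

1. *Almost surely, the pointwise limit $X^*_t=\lim_{s\to-\infty}X^\eta_{s,t}$ exists for all $t$ and does not depend on $\eta$. For almost every $H$, its conditional laws $\mu^H_t$ form the only family of probability measures with $\mu_sP^H_{s,t}=\mu_t$ for all $s\le t$. Under (D1), the Markov chain $(X^\eta_{0,n\tau})_{n\ge0}$ has a unique invariant measure.*
2. *For all $x,y,t$, we have $\mathbb E\,|\mathrm{Cov}_{\mu^H_t}(\sigma_x,\sigma_y)|\le Ce^{-c\operatorname{dist}(x,y)}$.*
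3. *If $V$ is finite, all solutions started at time $0$ have merged by time $c^{-1}\log(C|V|/\delta)$ with probability at least $1-\delta$.*
4. *If $g=0$ and $-H$ has the same law as $H$, then almost surely*
$$
\lim_{t\to\infty}\frac1t\int_0^tX^\eta_{0,s}(x)\,ds=0\qquad\text{for all }\eta\text{ and }x .
$$

By bounded convergence, part 4 also holds for the magnetisation $\mathbb E[X^\eta_{0,s}(x)\mid H]$. Hence $Q=0$.

The first corollary excludes transitions of any finite order in the moments of local observables.

**Corollary 2.2.** *Consider (1.1) with $h\xi_n$ replaced by $h_0+h\xi_n$, where the $\xi_n$ are bounded, i.i.d. and not almost surely constant. For local functions $f_1,\dots,f_k$, the map*
$$
(\beta,h_0,h)\mapsto\mathbb E\big[\mu^H_0(f_1)\cdots\mu^H_0(f_k)\big]
$$
*is infinitely differentiable on $(0,\infty)\times\mathbb R\times(0,\infty)$.*

The second shows that the field need only be uniform over a finite distance.

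**Corollary 2.3.** *Let $V\subseteq\mathbb Z^d$, and partition $\mathbb Z^d$ into the cubes $\ell z+\{0,\dots,\ell-1\}^d$, $z\in\mathbb Z^d$. Drive each cube by its own independent copy of a field of type (D1). Then there is $\ell_0$ such that (2.3) holds for all $\ell\ge\ell_0$. The constants $\ell_0,C,c$ depend only on $d,r,K,w$ and the law of the field.*

*Remark 2.4.* For weak fields and low temperatures, our constant $c$ is extremely small. The theorem is therefore compatible with apparent order on the time scale of a simulation. It also allows the stationary law of the magnetisation to be bimodal.

*Remark 2.5.* The geometry of the lattice is essential, as it is for constant fields [17]. On the $3$-regular tree, take $J=\beta$ on edges, $g=0$ and $|H|\le\beta/2$. A connected set of $n$ sites has $n+2$ boundary edges. For large $\beta$, Peierls' argument thus shows that the plus state in the field $-\beta/2$ gives mass at least $3/4$ to $\{\sigma_x=1\}$. By (2.2) and symmetry, the left-hand side of (2.3) is then at least $1/2$ at all times.

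The proof of Theorem 2.1 has three steps. First, we show that raising the field by $\varepsilon$ outweighs any boundary condition beyond a distance $R(\varepsilon)$. Second, we update $2^d$ families of large boxes in turn, and deduce that for $a<b$ and some $T$ independent of $V$,
$$
P^a_T(+,\cdot)\preceq P^b_T(-,\cdot).
$$
Third, we couple two copies of the driving field so that one stays below $a$ and the other above $b$ for a time $T$, after which they remain ordered.

## 3 Lemmas and proof

For finite $\Lambda\subseteq V$ and $u\in\mathbb R^\Lambda$, let $\mu^J_{\Lambda,u}$ be the probability measure on $\{-1,1\}^\Lambda$ with weights proportional to
$$
\exp\Big(\sum_{\{y,z\}\subseteq\Lambda}J_{yz}\sigma_y\sigma_z+\sum_{y\in\Lambda}u_y\sigma_y\Big).
$$
We omit the superscript unless the couplings are modified. In the first lemma, nothing is assumed about the field far from $x$.

**Lemma 3.1.** *For $\varepsilon>0$ there is an integer $R=R(d,r,K,\varepsilon)$ with the following property. Let $D\subseteq V$ be finite and $x\in D$. Let $v\in\mathbb R^D$ satisfy $v_y\ge\varepsilon$ whenever $\operatorname{dist}(x,y)\le R$. If $s$ has law $\mu^{2J}_{D,v}$, then $\mathbb E s_x\ge0$.*

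*Proof.* Put $\delta=\varepsilon/(4K)$. Choose $m\in\mathbb N$ such that
$$
(1+\delta)^m>(4mr+1)^d,\qquad 2\sum_{k>m}e^{-\varepsilon k}\le\tanh\varepsilon, \tag{3.1}
$$
and set $R=2mr$.

Given $s$, open each bond $\{y,z\}\subseteq D$ with $s_y=s_z$ independently with probability $p_{yz}=1-e^{-4J_{yz}}$. The joint weight of spins and bonds is proportional to
$$
e^{\sum_yv_ys_y}\prod_{\{y,z\}\text{ open}}p_{yz}\mathbf 1_{\{s_y=s_z\}}\prod_{\{y,z\}\text{ closed}}(1-p_{yz}).
$$
Let $B\subseteq D$, and condition on the bonds within $B$ and the spins outside $B$. Summing out the other bonds, we see that the clusters $\mathcal C$ formed by the open bonds within $B$ carry independent signs with means $\tanh v^B(\mathcal C)$, where
$$
v^B(\mathcal C)=\sum_{y\in\mathcal C}\Big(v_y+2\sum_{z\in D\setminus B}J_{yz}s_z\Big). \tag{3.2}
$$

Let $B_k=\{y\in D:\operatorname{dist}(x,y)\le kr\}$. Let $\mathcal C_k$ be the cluster of $x$ formed by the open bonds within $B_k$, and put $n_k=|\mathcal C_k\setminus B_{k-1}|$ for $k\ge1$. Let $E$ be the event that the cluster of $x$ in $D$ is not contained in $B_{2m}$. We claim that
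$$
E\subseteq\bigcup_{m<k\le2m}E_k,\qquad E_k=\{|\mathcal C_k|\ge k,\ n_k\le\delta|\mathcal C_k|\}. \tag{3.3}
$$
On $E$, we have $n_k\ge1$ for $1\le k\le2m$, because an open path from $x$ first leaves $B_{k-1}$ at a point of $B_k$. Since the $\mathcal C_k$ increase with $k$, the numbers $S_k=1+n_1+\dots+n_k$ satisfy
$$
k\le S_k\le|\mathcal C_k|\le(4mr+1)^d .
$$
If $n_k>\delta|\mathcal C_k|$ for all $m<k\le2m$, then $S_k\ge(1+\delta)S_{k-1}$ for these $k$. This contradicts (3.1) and proves (3.3).

The event $E_k$ is determined by the bonds within $B_k$. Sites of $B_{k-1}$ do not interact with $D\setminus B_k$. Hence, on $E_k$ with $k\le 2m$,
$$
v^{B_k}(\mathcal C_k)\ge\varepsilon|\mathcal C_k|-2Kn_k\ge\varepsilon k/2 .
$$
It follows that $\mathbb P(E_k,\,s_x=-1)\le e^{-\varepsilon k}$.

On $E^c$, formula (3.2) with $B=D$ shows that the conditional mean of $s_x$ is at least $\tanh\varepsilon$. Altogether,
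$$
\mathbb Es_x\ge\tanh(\varepsilon)\,\mathbb P(E^c)+\mathbb P(E)-2\,\mathbb P(E,\,s_x=-1)\ge\tanh\varepsilon-2\sum_{k>m}e^{-\varepsilon k}\ge0. \qquad\square
$$

Because $D$ and the distant fields were arbitrary, this single-site bound extends to a coupling on any set.

**Lemma 3.2.** *Let $A\subseteq\Lambda\subseteq V$ be finite. Let $u,u'\in\mathbb R^\Lambda$ satisfy $u'_y-u_y\ge\varepsilon$ whenever $\operatorname{dist}(y,A)\le R$. Then there is a coupling of $\sigma\sim\mu_{\Lambda,u}$ and $\sigma'\sim\mu_{\Lambda,u'}$ such that $\sigma\le\sigma'$ on $A$.*

*Proof.* *Step 1:* Fix $x\in A$. Take $\sigma,\sigma'$ independent and put $D=\{y:\sigma_y\ne\sigma'_y\}$. The sum $\sigma_y\sigma_z+\sigma'_y\sigma'_z$ equals $2\sigma'_y\sigma'_z$ if both sites lie in $D$, and vanishes if exactly one does. For $y\in D$, we also have $u_y\sigma_y+u'_y\sigma'_y=(u'_y-u_y)\sigma'_y$.

Thus, given $D$ and the common spins outside $D$, the restriction $\sigma'|_D$ has law $\mu^{2J}_{D,u'-u}$. Lemma 3.1 gives
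$$
\mathbb E\sigma'_x-\mathbb E\sigma_x=2\,\mathbb E\big[\mathbf 1_{\{x\in D\}}\sigma'_x\big]\ge0 .
$$

*Step 2:* We use induction on $|A|$, the case $A=\emptyset$ being trivial. By Step 1, we can sample the two spins at some $x\in A$ so that $\sigma_x\le\sigma'_x$. The conditional laws on $\Lambda\setminus\{x\}$ are Gibbs measures with fields $u_y+J_{xy}\sigma_x$ and $u'_y+J_{xy}\sigma'_x$. Their difference is at least $u'_y-u_y$, so the induction hypothesis applies to $A\setminus\{x\}\subseteq\Lambda\setminus\{x\}$. $\square$

A bounded box does not reach equilibrium in finite time. The next lemma absorbs the remaining error into a small change of the field.

**Lemma 3.3.** *For $n\in\mathbb N$ and $M,\varepsilon>0$ there is $t_0=t_0(n,M,\varepsilon,K,w)$ with the following property. Let $|\Lambda|\le n$ and $\|u\|_\infty\le M$. Let $\nu$ be the law at time $t_0$, from any initial state, of the dynamics on $\Lambda$ with flip rates $w(\sigma_x(\sum_{y\in\Lambda}J_{xy}\sigma_y+u_x))$. Then*
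$$
\mu_{\Lambda,u-\varepsilon}\preceq\nu\preceq\mu_{\Lambda,u+\varepsilon}.
$$

*Proof.* Let $\mu$ be either $\mu_{\Lambda,u-\varepsilon}$ or $\mu_{\Lambda,u}$, and let $\tilde\mu$ be obtained from it by raising the field by $\varepsilon$. Every configuration has $\mu$-mass at least $\alpha=(2e^{2(K+M+\varepsilon)})^{-n}$.

The density of $\tilde\mu$ with respect to $\mu$ is proportional to $G=\exp(\varepsilon\sum_y(\sigma_y-1))\le1$. The function $G-(1-e^{-2\varepsilon})\mathbf 1_{\{+\}}$ is increasing. If $F$ is an increasing event such that $F$ and $F^c$ are non-empty, the FKG inequality gives
$$
\tilde\mu(F)-\mu(F)=\frac{\mathrm{Cov}_\mu(\mathbf 1_F,G)}{\mu(G)}\ge(1-e^{-2\varepsilon})\,\mu(+)\,\mu(F^c)\ge(1-e^{-2\varepsilon})\alpha^2. \tag{3.4}
$$

Suppose that in a unit time interval each site has no ring of sign $-1$, and has a ring of sign $+1$ with $U\le w(K+M)$. Then every configuration is mapped to $+$. This event has probability at least $q=(e^{-1}(1-e^{-w(K+M)}))^n$.

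The measure $\mu_{\Lambda,u}$ is reversible for the dynamics, so $|\nu(F)-\mu_{\Lambda,u}(F)|\le(1-q)^{\lfloor t_0\rfloor}$. It suffices to choose $t_0$ so that this is at most the right-hand side of (3.4). $\square$

We can now reverse the order of the extremal solutions on all of $V$.

**Proposition 3.4.** *For $a<b$ there is $T=T(d,r,K,w,a,b)$ such that*
$$
P^a_T(+,\cdot)\preceq P^b_T(-,\cdot).
$$

*Proof.* We may assume that $V$ is finite. Indeed, by Lemma A.1 the dynamics on $V\cap[-n,n]^d$ converge to the dynamics on $V$, and $\preceq$ is preserved under weak limits.

Let $\varepsilon=(b-a)/3$, take $R$ from Lemma 3.1, and put
$$
\rho=R+r,\qquad k=2^d,\qquad L=2k\rho+r .
$$

*Step 1: The boxes.* Cut $\mathbb Z$ into intervals of length $L$, labelled alternately $0$ and $1$. For a torus with $N\ge2L$, cut $\mathbb Z/N\mathbb Z$ into $2\lfloor N/(2L)\rfloor$ alternately labelled intervals with lengths in $[L,2L]$. If $N<2L$, use a single interval.

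Products of these intervals are boxes with labels in $\{0,1\}^d$. Distinct boxes with the same label are at distance greater than $L$. Enumerate the labels by $j=1,\dots,k$, let $Q_j$ be the union of the boxes with label $j$, and put
$$
\Lambda_j=\{x\in V:\operatorname{dist}(x,Q_j)\le k\rho\}.
$$
Then $\Lambda_j$ is a union of pieces with at most $(3L)^d$ sites each, at mutual distances greater than $r$. Take $t_0$ from Lemma 3.3 with $n=(3L)^d$ and $M=K+|a|+|b|$, and set $T=kt_0$.

*Step 2: Censoring.* Consider the modified dynamics which, during $((j-1)t_0,jt_0]$, uses only the rings in $\Lambda_j$. Let $Y_j$ be its state at time $jt_0$ for the field $a$ and the initial state $+$. Let $Y'_j$ be the corresponding state for the field $b$ and the initial state $-$. By Lemma B.1,
$$
P^a_T(+,\cdot)\preceq\mathrm{Law}(Y_k),\qquad\mathrm{Law}(Y'_k)\preceq P^b_T(-,\cdot).
$$
It remains to couple the two chains so that $Y_k\le Y'_k$.

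*Step 3: One stage.* Let $\Gamma_j=\{x:Y_j(x)>Y'_j(x)\}$. We couple the $j$-th transitions so that
$$
\Gamma_j\subseteq\{x:\operatorname{dist}(x,\Gamma_{j-1}\setminus\Lambda_j)\le\rho\}. \tag{3.5}
$$
Given $Y_{j-1}$ and $Y'_{j-1}$, define fields on $\Lambda_j$ by
$$
u_y=g_y+a+\varepsilon+\sum_{z\in V\setminus\Lambda_j}J_{yz}Y_{j-1}(z),\qquad
u'_y=g_y+b-\varepsilon+\sum_{z\in V\setminus\Lambda_j}J_{yz}Y'_{j-1}(z).
$$
During stage $j$, the pieces of $\Lambda_j$ evolve independently, and Gibbs measures on $\Lambda_j$ factorise over them. By Lemma 3.3, the conditional law of $Y_j|_{\Lambda_j}$ is dominated by $\mu_{\Lambda_j,u}$, and that of $Y'_j|_{\Lambda_j}$ dominates $\mu_{\Lambda_j,u'}$.

We have $u'_y-u_y\ge\varepsilon$ unless $y$ is within distance $r$ of $\Gamma_{j-1}\setminus\Lambda_j$. Thus Lemma 3.2 applies with
$$
A=\{x\in\Lambda_j:\operatorname{dist}(x,\Gamma_{j-1}\setminus\Lambda_j)>\rho\}.
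$$
Gluing the three couplings gives $Y_j\le Y'_j$ on $A$. No spin changes outside $\Lambda_j$, so (3.5) follows.

*Step 4: Conclusion.* Suppose that $x\in\Gamma_k$. Applying (3.5) for $j=k,\dots,1$, we find sites $x_k=x,x_{k-1},\dots,x_0$ with $x_{j-1}\in\Gamma_{j-1}\setminus\Lambda_j$ and $\operatorname{dist}(x_j,x_{j-1})\le\rho$. All of them lie within distance $k\rho$ of $x$. But $x\in Q_j$ for some $j$, which forces $x_{j-1}\in\Lambda_j$. This contradiction shows that $\Gamma_k=\emptyset$. $\square$

The next lemma supplies the required coupling of the driving field.

**Lemma 3.5.** *Under each of (D1)–(D3), there are $a<b$ such that the following holds for every $T>0$. There are two copies $H,H'$ of the driving field on $[0,\infty)$ and a random time $S\ge0$, defined on a common probability space, such that $\mathbb P(S>t)\le Ce^{-ct}$ and*
$$
H\le a\text{ and }H'\ge b\ \text{ on }[S,S+T),\qquad H\le H'\ \text{ on }[S+T,\infty). \tag{3.6}
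$$

*Proof.* Under (D1), choose $a<b$ such that $\mathbb P(\xi_0\le a)$ and $\mathbb P(\xi_0\ge b)$ are positive. Take independent sequences $\xi,\tilde\xi$, and divide the indices into consecutive groups of length $n=\lceil T/\tau\rceil$. Call a group successful if $\xi\le a$ and $\tilde\xi\ge b$ throughout it. Groups are successful independently, with probability
$$
p=\big(\mathbb P(\xi_0\le a)\,\mathbb P(\xi_0\ge b)\big)^n>0. \tag{3.7}
$$
Let $\xi'$ equal $\tilde\xi$ up to the end of the first successful group, and $\xi$ afterwards. The switch occurs at a stopping time, so $\xi'$ has the law of $\xi$. Let $S$ be the time at which this group starts.

In the other two cases, write $H=\varphi(Z)$, with $\varphi$ the identity under (D3). Let $\tilde Z$ be an independent copy of $Z$, and let $\vartheta$ be the first time $t\ge T$ with $Z_t=\tilde Z_t$. Let $E$ be the event that
$$
\vartheta\le T+1,\qquad \varphi(Z)\le a\text{ and }\varphi(\tilde Z)\ge b\text{ on }[0,T],\qquad\varphi(Z)\le\varphi(\tilde Z)\text{ on }[T,\vartheta].
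$$
We choose $a,b$ so that $p:=\mathbb P(E)>0$ for every $T$.

- Under (D2), take $a=\min\varphi$ and $b=\max\varphi$. With positive probability, $Z$ stays at a minimiser until $T+1$, while $\tilde Z$ stays at a maximiser until $T$ and then reaches that minimiser before $T+1$.
- Under (D3), take $a=0$ and $b=1$. The pair has full support in $C([0,T+1];\mathbb R^2)$. So with positive probability $Z<0$ and $\tilde Z>1$ on $[0,T]$ and $\tilde Z_{T+1}<Z_{T+1}$. This implies $E$ by continuity.

Let $\mathcal S_t$ be the semigroup of $(Z,\tilde Z)$ on the $L^2$ space of its stationary law, and let $\Pi$ be the projection onto the constants. In both cases $\|\mathcal S_t-\Pi\|\to0$. The operator
$$
\mathcal Af(z,\tilde z)=\mathbb E_{z,\tilde z}\big[\mathbf 1_{E^c}f(Z_{T+1},\tilde Z_{T+1})\big]
$$
is a contraction with $\Pi\mathcal A\Pi=(1-p)\Pi$. Hence, for some $s>0$,
$$
\|\mathcal S_s\mathcal A\mathcal S_s\|\le1-p+2\|\mathcal S_s-\Pi\|\le1-p/2 .
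$$
Let $E_j$ be the event $E$ shifted in time by $j(T+1+2s)$. The probability that none of $E_0,\dots,E_{n-1}$ occurs is
$$
\langle1,(\mathcal S_s\mathcal A\mathcal S_s)^n1\rangle\le(1-p/2)^n .
$$
Put $S=j(T+1+2s)$ for the first $j$ such that $E_j$ occurs. The meeting time belonging to this event is a stopping time. Let $Z'$ follow $\tilde Z$ until that time and $Z$ afterwards. By the strong Markov property, $Z'$ has the law of $Z$, and $H'=\varphi(Z')$ satisfies (3.6). $\square$

*Proof of Theorem 2.1.* By (2.2), the event in (2.3) equals $\{X^+_{s,t}(x)\ne X^-_{s,t}(x)\}$, and it increases with $s$. We may therefore assume $s=0$. Under (D2) and (D3) this follows from stationarity. Under (D1), we first round $s$ up to a multiple of $\tau$ and adjust $C$.

Take $a<b$ from Lemma 3.5, then $T$ from Proposition 3.4, and then $H,H',S$ from Lemma 3.5. Fix a realisation of this triple with $S+T\le t$. By (2.2), (3.6) and Proposition 3.4,
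$$
P^H_{0,S+T}(+,\cdot)\preceq P^a_T(+,\cdot)\preceq P^b_T(-,\cdot)\preceq P^{H'}_{0,S+T}(-,\cdot).
$$
Since $H\le H'$ from time $S+T$ on, we obtain $P^H_{0,t}(+,\cdot)\preceq P^{H'}_{0,t}(-,\cdot)$.

Write $m^\pm(H)=P^H_{0,t}(\pm,\{\sigma_x=1\})\in[0,1]$. We have shown that $m^+(H)\le m^-(H')$ on $\{S+T\le t\}$. As $H$ and $H'$ have the same law,
$$
\begin{aligned}
\mathbb P\big(X^+_{0,t}(x)\ne X^-_{0,t}(x)\big)&=\mathbb E\big[m^+(H)-m^-(H)\big]\\
&=\mathbb E\big[m^+(H)-m^-(H')\big]\le\mathbb P(S+T>t).
\end{aligned}
$$
This proves (2.3).

*Part 1.* As $s\downarrow-\infty$, $X^+_{s,t}$ decreases and $X^-_{s,t}$ increases. By (2.3), their limits agree almost surely for all integer $t$. By Lemma A.1, the maps $\eta\mapsto X^\eta_{s,t}$ are continuous. The limits therefore agree for all $t$, and $X^*_t=X^{X^*_s}_{s,t}$. This gives $\mu^H_sP^H_{s,t}=\mu^H_t$.

If $(\mu_t)$ is any such family and $f$ is local, then for almost every $H$
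$$
\mu_t(f)=\int\mathbb E\big[f(X^\eta_{s,t})\mid H\big]\,\mu_s(d\eta)\longrightarrow\mu^H_t(f)\qquad(s\to-\infty),
$$
because the integrand converges uniformly in $\eta$. Under (D1), the same argument without conditioning shows that the law of $X^*_0$ is the unique invariant measure.

*Part 2.* Let $k=\lfloor(\operatorname{dist}(x,y)-1)/(2r)\rfloor$. We may assume $k\ge1$. Take $\gamma$ from Lemma A.1. Start the system restricted to the ball of radius $kr$ around $x$ from $+$ at time $t-k/\gamma$. By Lemma A.1 and (2.3), its spin at $(x,t)$ equals $X^*_t(x)$ outside an event of probability at most $e^{-k}+Ce^{-ck/\gamma}$. The same holds for $y$. The two balls are disjoint, so the approximating spins are independent given $H$. The covariance bound follows.

*Part 3.* Sum (2.3) over $x\in V$.

*Part 4.* Set $\tau=1$ under (D2) and (D3). The field and the rings are jointly mixing under the time shift by $\tau$. By the ergodic theorem, the time average of $X^*_s(x)$ converges almost surely to $\tau^{-1}\int_0^\tau\mathbb EX^*_s(x)\,ds$.

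Changing the sign of $H$ and the signs of all rings preserves their law and turns $X^*$ into $-X^*$. The limit is therefore zero. Finally, by (2.3) and Fubini's theorem, the set $\{s\ge0:X^+_{0,s}(x)\ne X^-_{0,s}(x)\}$ almost surely has finite Lebesgue measure. Outside this set, $X^\eta_{0,s}(x)=X^*_s(x)$ for all $\eta$. $\square$

*Proof of Corollary 2.2.* Let $\theta=(\beta,h_0,h)$ range over a small closed ball. Here $g=\beta h_0$ and $H_t=\beta h\xi_{\lfloor t/\tau\rfloor}$. If the ball is small enough, we can use the same $K,a,b$, and the same lower bound on (3.7), throughout it. Thus (2.3) holds uniformly in $\theta$.

Take $k$ copies $X^{+,i}$ of the dynamics with the same $\xi$ and independent rings. Put
$$
F_n=\prod_{i=1}^kf_i\big(X^{+,i}_{-n\tau,0}\big),\qquad D_n=F_{n+1}-F_n .
$$
The function in question equals $F_0+\sum_{n\ge0}\mathbb ED_n$. The $D_n$ are uniformly bounded, and $\mathbb ED_n^2\le Ce^{-cn}$ by (2.3).

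Let $\mathcal G$ be generated by $\xi$ and by the sites, times and signs of all rings. For a ring with sign $\iota$ at time $t$, the thresholds
$$
w\big(-\iota\beta(j+h_0+h\xi_{\lfloor t/\tau\rfloor})\big),\qquad j=-2d,-2d+2,\dots,2d,
$$
divide $(0,1)$ into $2d+2$ intervals. Call the index of the interval containing $U$ the *type* of the ring. The update performed at a ring is determined by its sign and type, in a way which does not depend on $\theta$.

Given $\mathcal G$, the types are independent. Since $\xi$ is bounded, their probabilities are uniformly bounded below and have uniformly bounded $\theta$-derivatives of every order.

By Lemma A.1, $D_n$ depends only on the types in a $\mathcal G$-measurable set of $N_n$ rings, where $\mathbb EN_n^p\le C_p(n+1)^{p(d+1)}$ for all $p\in\mathbb N$. Thus $\mathbb E[D_n\mid\mathcal G]$ is a finite linear combination, with coefficients independent of $\theta$, of products of $N_n$ type probabilities. The product rule gives, for every multi-index $\alpha$,
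$$
\big|\partial_\theta^\alpha\,\mathbb E[D_n\mid\mathcal G]\big|\le C_\alpha(1+N_n)^{|\alpha|}\,\mathbb E\big[|D_n|\,\big|\,\mathcal G\big].
$$
By dominated convergence, $\mathbb ED_n$ is smooth. By the Cauchy–Schwarz inequality,
$$
|\partial_\theta^\alpha\,\mathbb ED_n|\le C_\alpha(n+1)^{|\alpha|(d+1)}e^{-cn/2}.
$$
Hence the series converges uniformly together with all its derivatives. $\square$

*Proof of Corollary 2.3.* We use a doubling argument in the manner of [3]. Let
$$
\psi(n)=\sup_{x\in V}\mathbb P\big(X^+_{0,n\tau}(x)\ne X^-_{0,n\tau}(x)\big),
$$
which is non-increasing in $n$. Put $\kappa=\lceil\gamma\tau\rceil$, with $\gamma$ from Lemma A.1.

The proof of (2.3) under (D1) also applies to a system which meets at most $2^d$ cubes. One calls a group successful if it is successful for each of these cubes, which has probability at least $p^{2^d}$. If $\ell\ge2\kappa nr+1$, a ball of radius $\kappa nr$ meets at most $2^d$ cubes. Lemma A.1 then gives
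$$
\psi(n)\le C_1e^{-c_1n}+e^{-n}, \tag{3.8}
$$
with $C_1,c_1>0$ independent of $\ell$.

Next, suppose that $X^+_{0,2n\tau}(x)\ne X^-_{0,2n\tau}(x)$. Then $X^+_{n\tau,2n\tau}(x)\ne X^-_{n\tau,2n\tau}(x)$. Moreover, outside an event of probability at most $e^{-n}$, the configurations $X^\pm_{0,n\tau}$ differ somewhere within distance $\kappa nr$ of $x$. These two disagreement events are independent. So, for every $\ell$,
$$
\psi(2n)\le(3\kappa rn)^d\psi(n)^2+e^{-n}.
$$
Consequently,
$$
y(n)=2^{d+1}(3\kappa rn)^d\big(\psi(n)+e^{-n/2}\big)\quad\text{satisfies}\quad y(2n)\le y(n)^2 .
$$
By (3.8), there is $n_0$ such that $y(n_0)\le1/2$ for all $\ell\ge\ell_0:=2\kappa n_0r+1$. Then $\psi(2^jn_0)\le2^{-2^j}$ for all $j\ge0$. By monotonicity, $\psi(n)\le2^{-n/(2n_0)}$ for $n\ge n_0$.

To pass to arbitrary times, round $s$ up and $t$ down to multiples of $\tau$. Rounding $s$ only enlarges the event in (2.3). For $t\in[n\tau,(n+1)\tau)$ and $n\ge1$, Lemma A.1 bounds the probability of disagreement at $(x,t)$ by $(3\kappa rn)^d\psi(n)+e^{-n}$, which decays exponentially. $\square$

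## Appendix A. Finite speed of propagation

Fix $x\in V$ and $s\le t$. A *chain* of length $k$ is a sequence of rings $(x_1,t_1),\dots,(x_k,t_k)$ with $x_1=x$, $t\ge t_1>\dots>t_k>s$ and $\operatorname{dist}(x_i,x_{i+1})\le r$. Chains do not depend on the signs, the marks or the field.

**Lemma A.1.** *Let $\gamma=2e^2(2r+1)^d$. For every positive integer $k\ge\gamma(t-s)$, a chain of length $k$ exists with probability at most $e^{-k}$. If none exists, then $X^\eta_{s,t}(x)$ agrees, for all $\eta$, with the corresponding spin of the system restricted to $\{y\in V:\operatorname{dist}(x,y)\le kr\}$. Only rings on chains enter the computation of $X^\eta_{s,t}(x)$, and their number $\mathcal N$ satisfies*
$$
\mathbb E\mathcal N^p\le C_p(1+t-s)^{p(d+1)}\qquad\text{for all }p\in\mathbb N .
$$

*Proof.* The expected number of chains of length $k$ is at most
$$
\frac{\big(2(2r+1)^d(t-s)\big)^k}{k!}\le\Big(\frac{2e(2r+1)^d(t-s)}k\Big)^k\le e^{-k}.
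$$
In particular, almost surely only finitely many rings lie on chains.

The spin at $(x,t)$ is determined by $\eta_x$, the rings at $x$, the field, and the spins within distance $r$ just before these rings. Iterating this description explores exactly the rings on chains, and defines $X^\eta_{s,t}(x)$. If there is no chain of length $k$, the exploration stays within distance $kr$ of $x$.

Let $\mathcal N_k$ be the number of rings in $(s,t]$ within distance $kr$ of $x$. It is Poisson with mean at most $2(t-s)(2kr+1)^d$. Put $k_0=\lceil\gamma(t-s)\rceil+1$. Splitting according to the length of the longest chain gives
$$
\mathbb E\mathcal N^p\le\mathbb E\mathcal N_{k_0}^p+\sum_{k>k_0}\big(\mathbb E\mathcal N_k^{2p}\big)^{1/2}e^{-k/2},
$$
which implies the moment bound. $\square$

## Appendix B. Censoring in continuous time

We need the inequality of [24] for general rates $w$; compare also [14].

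**Lemma B.1.** *Let $V$ be finite and $H\equiv a$. Let $\Lambda(t)\subseteq V$, $t\in[0,T]$, be deterministic and piecewise constant. Let $\nu^\pm$ be the law at time $T$ of the dynamics started from $\pm$ which uses a ring $(x,t)$ only if $x\in\Lambda(t)$. Then*
$$
P^a_T(+,\cdot)\preceq\nu^+,\qquad\nu^-\preceq P^a_T(-,\cdot).
$$

*Proof.* Let $\mu=\mu_{V,g+a}$. The generator is $\sum_x\mathcal L_x$ with $\mathcal L_xf(\sigma)=c_x(\sigma)(f(\sigma^x)-f(\sigma))$, where $c_x$ is the flip rate and $\sigma^x$ is $\sigma$ flipped at $x$. By detailed balance, each $\mathcal L_x$ is self-adjoint in $L^2(\mu)$. For increasing $f$ and $\phi$,
$$
\langle f,\mathcal L_x\phi\rangle_\mu=-\frac12\sum_\sigma\mu(\sigma)c_x(\sigma)\big(f(\sigma^x)-f(\sigma)\big)\big(\phi(\sigma^x)-\phi(\sigma)\big)\le0 .
$$

Let $f_t$ be the $\mu$-density of the censored dynamics started from $+$. Then $f_0=\mathbf 1_{\{+\}}/\mu(+)$, and self-adjointness gives $\partial_tf_t=\sum_{x\in\Lambda(t)}\mathcal L_xf_t$. The semigroups generated by these partial sums preserve increasing functions, so $f_t$ is increasing.

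For increasing $\phi$, the function $\phi_t=P^a_{T-t}\phi$ is increasing as well. Hence
$$
\frac d{dt}\langle f_t,\phi_t\rangle_\mu=-\sum_{x\in V\setminus\Lambda(t)}\langle f_t,\mathcal L_x\phi_t\rangle_\mu\ge0 .
$$
Comparing $t=0$ with $t=T$ yields $P^a_T\phi(+)\le\nu^+(\phi)$. For the initial state $-$, the density is decreasing and the inequality is reversed. $\square$

## References

1. M. Acharyya. Nonequilibrium phase transition in the kinetic Ising model: dynamical symmetry breaking by randomly varying magnetic field. *Phys. Rev. E* 58, 1998. arXiv:cond-mat/9711191.
2. M. Aizenman, M. Harel, R. Peled. Exponential decay of correlations in the 2D random field Ising model. *J. Stat. Phys.* 180, 2020.
3. M. Aizenman, R. Holley. Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin Shlosman regime. In *Percolation Theory and Ergodic Theory of Infinite Particle Systems*, Springer, 1987.
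4. M. Aizenman, J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130, 1990.
5. J. J. Alonso, M. A. Muñoz. Temporally disordered Ising models. *Europhys. Lett.* 56, 2001. arXiv:cond-mat/0012359.
6. J. Bricmont, A. Kupiainen. Phase transition in the 3d random field Ising model. *Comm. Math. Phys.* 116, 1988.
7. O. Butkovsky, M. Scheutzow. Couplings via comparison principle and exponential ergodicity of SPDEs in the hypoelliptic setting. *Comm. Math. Phys.* 379, 2020. arXiv:1907.03725.
8. B. K. Chakrabarti, M. Acharyya. Dynamic transitions and hysteresis. *Rev. Mod. Phys.* 71, 1999. arXiv:cond-mat/9811086.
9. N. Crawford, W. De Roeck. Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-reversible perturbations. arXiv:1612.02620.
10. F. Delarue, R. Maillet, E. Tanré. Ergodicity of some stochastic Fokker–Planck equations with additive common noise. arXiv preprint, 2024.
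11. J. Ding, J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. *Invent. Math.* 224, 2021.
12. L. E. Dubins, D. A. Freedman. Invariant probabilities for certain Markov processes. *Ann. Math. Statist.* 37, 1966.
13. R. G. Edwards, A. D. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* 38, 1988.
14. J. A. Fill, J. Kahn. Comparison inequalities and fastest-mixing Markov chains. *Ann. Appl. Probab.* 23, 2013.
15. J. Hausmann, P. Ruján. Stationary properties of a randomly driven Ising ferromagnet. *Phys. Rev. Lett.* 79, 1997. arXiv:cond-mat/9708073.
16. J. Hausmann, P. Ruján. The randomly driven Ising ferromagnet, Parts I and II. *J. Phys. A* 32, 1999. arXiv:cond-mat/9804230 and cond-mat/9804233.
17. J. Jonasson, J. E. Steif. Amenability and phase transition in the Ising model. *J. Theoret. Probab.* 12, 1999.
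18. T. Kamihigashi, J. Stachurski. An order-theoretic mixing condition for monotone Markov chains. *Statist. Probab. Lett.* 82, 2012.
19. J. L. Lebowitz. GHS and other inequalities. *Comm. Math. Phys.* 35, 1974.
20. T. M. Liggett. *Interacting Particle Systems*. Springer, 1985.
21. F. Martinelli, E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. *Comm. Math. Phys.* 161, 1994.
22. M. Neuß. Ergodicity for singular-degenerate porous media equations. arXiv preprint, 2019.
23. S. Oliver-Bonafoux, R. Toral, A. Chakrabarti. Stochastic field effects in a two-state system: symmetry breaking and symmetry restoring. arXiv:2412.15662.
24. Y. Peres, P. Winkler. Can extra updates delay mixing? *Comm. Math. Phys.* 323, 2013.
25. S. Sheffield. Random surfaces. *Astérisque* 304, 2005.
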